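\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\se}{\mathsf e}
\newcommand{\sh}{\mathsf h}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
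\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\begin{document}
\title[Expanding curves and existential closedness]{Expanding translates of curves and existential closedness for Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi:X\to S$ be the uniformization of a connected Shimura variety. Eterovi\'c and Zhao conjectured that every broad and free algebraic subvariety of $X\times S$ has a Zariski dense set of points on the graph of $\pi$. We prove the conjecture whenever the adjoint group of $S$ is $\Q$-simple, for instance for $\mathcal A_g$, and we show that it fails in every other case. The proof starts from the limiting distribution of expanding translates of the curves that algebraic varieties trace on the boundary of $X$. These curves can lie inside the usual obstructions to equidistribution. We get past the obstructions by a conservation law for intersection numbers averaged over an invariant measure.
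\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Take a curve in a finite volume homogeneous space and push it by a diagonal flow. When do its translates equidistribute? This was answered by Shah for $\SO(n,1)$ and $\SL(n,\R)$ \cite{Sh09a,Sh09b}, by L.~Yang \cite{LY} and Shin \cite{Shin} for products of groups $\SO(n,1)$, and by P.~Yang \cite{PY} for analytic curves in any semisimple group. The answers have a common form: equidistribution holds if the curve avoids a family of algebraic obstructions.

In applications one may have no control over the curve. Consider an algebraic curve in a product of upper half-planes. Close to the boundary it is swept out by expanding translates of a real curve under a product of copies of $\SO(2,1)$, and nothing prevents that real curve from lying in an obstruction. The same is true in every Hermitian symmetric domain. We study these curves with no avoidance hypothesis, and use them to solve systems of algebraic equations in $z$ and $\pi(z)$, where $\pi$ is an automorphic map. This is the \emph{existential closedness} problem, which originates in Zilber's work on the exponential function \cite{Zil}.

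\subsection{Main result}
Let $S=\Gamma\backslash X$ be a connected Shimura variety of dimension $n\ge1$, with adjoint $\Q$-group $\mathbf G$, and put $G=\mathbf G(\R)^\circ$. We take the arithmetic group $\Gamma$ to be neat, which is harmless since we may pass to a finite cover. Let $X\subset\C^n\subset\check X$ be the bounded realization and the compact dual. Write $\pi:X\to S$ for the quotient map and $E_\pi\subset X\times S$ for its graph.

A \emph{geodesic subspace} of $X$ is a complete connected totally geodesic complex submanifold $Y$. Its Zariski closure $\check Y\subset\check X$ is its compact dual, and $\check Y\cap X=Y$. The components $T$ of the preimages of the proper special subvarieties of $S$ form a countable family of geodesic subspaces. We call a point or an irreducible subvariety of $S$ \emph{generic} if it lies in no proper special subvariety. A subset of $\check X$ is \emph{generic} if it lies in no $\check T$.

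\begin{thm}\label{main}
Suppose that $\mathbf G$ is $\Q$-simple. Let $V\subset\check X\times S$ be an irreducible closed subvariety that meets $X\times S$, with $\dim V\ge n$. Assume that the Zariski closures of the two projections of $V$ are generic, and that the projection to $\check X$ is not a point. Then $V\cap E_\pi$ is Zariski dense in $V$.
\end{thm}

Eterovi\'c and Zhao call an irreducible $V\subset\C^n\times S$ \emph{broad} if, for each $\Q$-factor of $\mathbf G$ with associated Shimura variety $S_1$ of dimension $n_1$, the image of $V$ in $\C^{n_1}\times S_1$ has dimension at least $n_1$. They call $V$ \emph{free} if its projection to $S$ lies in no proper weakly special subvariety and its projection $Z$ to $\C^n$ has $\pi(Z\cap X)$ Zariski dense in $S$. They conjecture that $V\cap E_\pi$ is Zariski dense in every broad and free $V$ \cite[Conjecture 1.3]{EZ}. We decide this for every $S$.

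\begin{thm}\label{iff}
The conjecture of Eterovi\'c and Zhao holds for $S$ if and only if $\mathbf G$ is $\Q$-simple.
\end{thm}

For a concrete case, let $S$ be $\mathcal A_g$ with a level structure, and apply Theorem~\ref{main} to the product of a subvariety of $\check X$ with the closure of the Torelli locus.

\begin{cor}
Let $g\ge2$. Let $Z$ be a generic irreducible variety of symmetric $g\times g$ matrices that meets the Siegel space $\HH_g$, has positive dimension, and has codimension at most $3g-3$. Then period matrices of compact Riemann surfaces of genus $g$ are Zariski dense in $Z$.
\end{cor}

\subsection{Reduction to geodesic subspaces}\label{reduction}
We deduce Theorem~\ref{main} from three results. The first is an equidistribution theorem.

Let $G_0$ be a connected linear semisimple Lie group with Lie algebra $\fg$, and let $\rho:\SL(2,\R)\to G_0$ be nontrivial. Let $\fs\subset\fg$ be the image of $\mathfrak{sl}(2,\R)$, and let $\se,\sh\in\fs$ be the images of $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. Put
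\[
u(r)=\exp(r\se),\qquad a(y)=\exp\bigl(\tfrac12(\log y)\sh\bigr).
\]
In any representation, a subscript $j$ denotes the $j$-eigenspace of $\sh$. Let $N^+=\exp\fg_{>0}$, $N^-=\exp\fg_{<0}$ and $Q=Z_{G_0}(\sh)N^-$. We consider analytic curves $\varphi$ in $G_0$, defined on an interval about $0$, such that
\begin{equation}\label{horizontal}
\varphi(s)^{-1}\varphi'(s)\in\se+\fg_{<2}\qquad\text{for all }s.
\end{equation}

\begin{thm}\label{equi}
Let $\varphi$ satisfy \eqref{horizontal}. There exist $g\in\varphi(0)N^-$, a subgroup $M\subset G_0$ that contains $\rho(\SL(2,\R))$ and is generated by unipotent one-parameter subgroups, an interval $I$ about $0$ with $\varphi(I)\subset gMQ$, and an analytic $\kappa:I\to Z_{G_0}(\sh)$ with $\kappa(0)=1$, such that the following holds. For every Lie group $L\supset G_0$, lattice $\Lambda<L$, point $x\in\Lambda\backslash L$, compact interval $I'\subset I$ and $f\in C_c(\Lambda\backslash L)$,
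\[
\lim_{y\to0}\int_{I'}f\bigl(x\varphi(s)a(y)\bigr)\,ds=\int_{I'}\int f\bigl(x'\kappa(s)\bigr)\,d\mu(x')\,ds,
\]
where $\mu$ is the homogeneous probability measure on $\overline{xgM}$. In particular, for each $m\in M$ there are $s_k\to0$ and $y_k\to0$ with
\begin{equation}\label{approach}
x\varphi(s_k)a(y_k)\to xgm.
\end{equation}
\end{thm}

The second result says that an algebraic variety accumulates, modulo $\Gamma$, on a geodesic subspace of at least the same dimension.

\begin{thm}\label{cluster}
Let $X_0\subset X$ be a geodesic subspace. Let $\check Z\subset\check X_0$ be an irreducible closed subvariety of dimension $d$ with $Z=\check Z\cap X_0$ nonempty, and let $\mathcal E$ be a countable union of proper closed subvarieties of $\check Z$. Then there are a geodesic subspace $Y\subset X_0$ with $\dim Y\ge d$ and a point $b\in(\check Y\cap\check Z)\setminus\mathcal E$ with the following property. For all $x\in G$ and $p\in Y$ there are $z_k\in Z$ such that $z_k\to b$ and $\pi(xz_k)\to\pi(xp)$.
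\end{thm}

The third result treats geodesic subspaces.

\begin{thm}\label{geodesic}
Suppose that $\mathbf G$ is $\Q$-simple. Let $Y$ be a generic geodesic subspace of dimension $k\ge1$, and let $W\subset S$ be a generic irreducible closed subvariety of codimension $k$. Then $\pi(Y)\cap W$ is Zariski dense in $W$.
\end{thm}

The difficulty here is that $\pi(Y)$ need not be dense in $S$ for the usual topology.

\begin{ex}\label{example}
Let $g\ge2$, $R>0$ and $\alpha\in\R^{g-1}\setminus\Q^{g-1}$. Consider the geodesic subspace
\[
Y=\left\{\begin{pmatrix}\tau&\tau\alpha\\ \alpha^t\tau&\alpha^t\tau\alpha+iR\end{pmatrix}:\tau\in\HH_{g-1}\right\}\subset\HH_g .
\]
Its group $\mathrm{Sp}(2g-2,\R)$ is an irrational Levi subgroup of the Jacobi group, and lies in no smaller $\Q$-group. By Ratner's theorem, the closure of $\pi(Y)$ is the image of the real hypersurface $\{\tau':((\im\tau')^{-1})_{gg}=1/R\}$. So $Y$ is generic, although for large $R$ its image misses any given compact subset of $\mathcal A_g$. Since $Y$ has codimension $g$, Theorem~\ref{geodesic} recovers the sharp bound $g-1$ of \cite{GMST} for the dimension of a compact generic subvariety of $\mathcal A_g$.
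\end{ex}

\subsection{Related results}
For the modular function $j$, Eterovi\'c and Herrero \cite{EH} treated varieties with dominant first projection. Aslanyan and Kirby \cite{AK} solved a blurred version of the problem by combining the Ax--Schanuel theorem with the open mapping theorem, and we use that combination in Section~\ref{sec:ec}. Gallinaro \cite{Gal} brought Ratner's theorem to the subject. Products of modular curves are the topic of Aslanyan's recent paper \cite{Asl}, which considers the extension of $j$ to both half-planes and shows that the formulation on the upper half-plane alone is false. The easy half of Theorem~\ref{iff} extends this failure to all non-simple groups.

For general Shimura varieties, the closest work is \cite{EZ}. It proves the conjecture when $V$ dominates $\C^n$, and it considers products $Y\times W$ with $Y$ totally geodesic. Example~\ref{example} shows that the Euclidean density of $\pi(Y)\cap W$ in $W$ asserted in \cite[Theorem 1.2]{EZ} needs more than freeness. We therefore prove Theorem~\ref{geodesic} independently. To our knowledge Theorem~\ref{main} is new already for $\mathcal A_2$.

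The closures of the sets $\pi(Y)$ were described by Ullmo and Yafaev \cite{UY}. Rescaling a holomorphic curve at a general boundary point is an idea of Mok, developed by Chan and Mok \cite{CM}. Curves satisfying conditions close to \eqref{horizontal} were studied by Khalil \cite{Kha}. Our proof of Theorem~\ref{equi} follows Shah's scheme, as used in \cite{Sh09a,Sh09b,LY,PY,Shin}. The only change is that it is run inside a group $M$ attached to the curve, which need not be reductive. The main new ingredients are the dimension bound in Theorem~\ref{cluster} and Proposition~\ref{conservation}.

\subsection{Paper organization and proof outline}
Section~\ref{sec:dyn} proves Theorem~\ref{equi}. In Section~\ref{sec:boundary} we show that boundary arcs of holomorphic curves satisfy \eqref{horizontal}. We then prove Theorem~\ref{cluster} by descending through boundary components.

Section~\ref{sec:cons} deals with obstructions. If $Y$ is generic and its group has a non-dense orbit, then the closure of $\pi(Y)$ contains a real family of parallel copies of $Y$. We show that if none of them meets $W$ transversally, then neither does any member of the complexified family. In Section~\ref{sec:ec} we apply Theorem~\ref{equi} at the boundary of that family and obtain a larger geodesic subspace with the same defect. Iterating, we reach $X$, which contradicts the Ax--Schanuel theorem. This proves Theorem~\ref{geodesic}. Together with Theorem~\ref{cluster} it gives approximate points of $V\cap E_\pi$, which we perturb to exact ones.

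\section{Linear dynamics and equidistribution of limit measures}\label{sec:dyn}

\subsection{A normal form}
The logarithmic derivative of $r\mapsto a(y)^{-1}\varphi(s)^{-1}\varphi(s+ry)a(y)$ is $y\Ad(a(y))^{-1}(\varphi^{-1}\varphi')(s+ry)$. By \eqref{horizontal} this tends to $\se$ as $y\to0$. Hence, locally uniformly,
\begin{equation}\label{rescale}
a(y)^{-1}\varphi(s)^{-1}\varphi(s+ry)a(y)\to u(r).
\end{equation}
Let $w=\rho\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The set $QwQ=N^-wQ$ is open, contains $u(1)$, and is stable under conjugation by $a(y)$. So there are $s_*$ and $n_*\in N^-$ with $\varphi(s_*)\in\varphi(0)n_*wQ$. Put $g=\varphi(0)n_*$. Replacing $\varphi$ by $g^{-1}\varphi$ and $x$ by $xg$, we assume that
\[
g=1,\qquad\varphi(0)\in N^-,\qquad\varphi(s_*)\in wQ.
\]
On an interval $I$ about $0$ we can write $\varphi=pcn$, with $p,c,n$ analytic curves in $N^+$, $Z_{G_0}(\sh)$, $N^-$ and $p(0)=c(0)=1$. Condition \eqref{horizontal} gives
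\begin{equation}\label{pprime}
p^{-1}p'\in\Ad(c)\se+\fg_1 .
\end{equation}
Let $M$ be generated by $\rho(\SL(2,\R))$ and the groups $\exp(\R\log p(s))$, $s\in I$. It is the identity component of a real algebraic group. Its Lie algebra $\fm$ is an $\fs$-module, so $\Ad(c(s))\se\in\fm_2$ and $[\fm_0,\se]=\fm_2$. After shrinking $I$, with $M$ unchanged, we find an analytic $m:I\to Z_M(\sh)$ with $m(0)=1$ and $\Ad(m)\se=\Ad(c)\se$. Put $\psi=pm$ and $\kappa=m^{-1}c$. Then $\psi$ takes values in $M$ and satisfies \eqref{horizontal}, we have $\psi Q=\varphi Q$, and
\begin{equation}\label{compare}
\varphi(s)a(y)=\psi(s)a(y)\kappa(s)\cdot a(y)^{-1}n(s)a(y),\qquad a(y)^{-1}n(s)a(y)\to1 .
\end{equation}

\subsection{Expansion in linear representations}
\begin{lem}\label{basic}
Let $\mathcal V$ be a finite-dimensional representation of $G_0$, and let $I'\subset I$ be a compact interval of positive length.
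\begin{enumerate}
\item If $\psi(s)^{-1}v\in\mathcal V_{\le0}$ for all $s\in I'$, then $M$ fixes $v$.
\item There is $c_0>0$ with $\sup_{s\in I'}\norm{a(y)^{-1}\psi(s)^{-1}v}\ge c_0\norm v$ for all $v\in\mathcal V$ and $y\le1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The group $Q$ preserves $\mathcal V_{\le0}$, so by analyticity $\varphi(s)^{-1}v\in\mathcal V_{\le0}$ for every $s$. At $s_*$ this says $v\in\mathcal V_{\ge0}$. Therefore $p(s)^{-1}v\in\mathcal V_{\ge0}\cap\mathcal V_{\le0}=\mathcal V_0$ wherever $p$ is defined, and in particular $v\in\mathcal V_0$. Since $p(s)^{-1}v-v\in\mathcal V_{>0}$, every $p(s)$ fixes $v$. Differentiating at $0$ and using \eqref{pprime}, we get $\se v=0$. As $\sh v=0$, the algebra $\fs$ kills $v$.

(2) Suppose that $\psi(s)^{-1}v\in\mathcal V_{<0}$ on $I'$. By (1), $v$ is $M$-fixed, so $v\in\mathcal V_0\cap\mathcal V_{<0}=0$. Hence the supremum over $I'$ of the size of the $\mathcal V_{\ge0}$-component of $\psi(s)^{-1}v$ is a norm in $v$. Finally, $a(y)^{-1}$ does not contract $\mathcal V_{\ge0}$.
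\end{proof}

\subsection{Proof of Theorem~\ref{equi}}
We use the following standard form of non-divergence \cite{DM,KM}, and of Ratner's measure classification \cite{Rat1} combined with linearization \cite{DM,MS}. See \cite[Theorems 2.1, 2.2 and 4.1]{Sh96}, and \cite{Sh09b,PY} for analytic curves. The only property of the curve that enters is that its matrix coefficients span a finite-dimensional space of analytic functions.

\begin{prop}\label{linearization}
Let $H$ be a connected Lie group with a lattice $\Delta$, let $\psi:I'\to H$ be analytic, and let $a_k\in H$. Let $\nu_k$ be the image of normalized Lebesgue measure under $s\mapsto\Delta\psi(s)a_k$. For $v\in\bigwedge\fh$ put $\norm v_k=\sup_s\norm{a_k^{-1}\psi(s)^{-1}v}$.
\begin{enumerate}
\item If there is $c_0>0$ with $\norm v_k\ge c_0\norm v$ for all $k$ and $v$, then $\{\nu_k\}$ is tight.
\item Suppose that $\nu_k$ tends to a probability measure that is invariant under a nontrivial $\Ad$-unipotent one-parameter subgroup $U$, but not under $H$. Then there is a proper closed connected subgroup $R$, containing a conjugate of $U$, with these properties: $\Delta R$ is closed; the $\Delta$-orbit of a generator $p_R$ of $\bigwedge^{\dim R}\Lie(R)$ is closed and discrete; and $\norm{v_k}_k$ is bounded for some $v_k\in\Delta p_R$.
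\end{enumerate}
\end{prop}

Conjugating $\Lambda$, we take $x$ to be the identity coset. By Ratner's orbit closure theorem \cite{Rat2}, $\overline{xM}=xH$ for a closed connected group $H\supset M$ in which $\Delta=\Lambda\cap H$ is a lattice. Let $y_k\to0$ and $a_k=a(y_k)$. We apply Lemma~\ref{basic} to $\mathcal V=\bigwedge\Lie(L)$, which contains $\bigwedge\fh$. By part (2) the measures $\nu_k$ are tight. By \eqref{rescale} for $\psi$, every limit is invariant under $U=u(\R)$.

Suppose that some limit is not $H$-invariant, and take $R$ and $v_k$ as above. By Lemma~\ref{basic}(2) the $v_k$ are bounded, so along a subsequence they equal a fixed $v$. Since $\norm v_k$ is bounded, $\psi(s)^{-1}v\in\mathcal V_{\le0}$ on $I'$, and so $M$ fixes $v$. The set $\Delta M$ is dense in $H$, so $Hv$ lies in the discrete set $\Delta v$. Hence $H$ fixes $v$, and $R$ is normal in $H$. Now $\Lie(R)$ is an ideal containing $\se$. It contains $\fs$, and therefore every $\fh_j$ with $j\ne0$. Thus $M\subset R$. As $\Delta R$ is closed, $R=H$, a contradiction.

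So $x\psi(s)a(y)$ equidistributes in $xH$ over every subinterval of $I$. To conclude, use \eqref{compare} and cut $I'$ into intervals on which $\kappa$ is almost constant. Shrinking $I'$ to $0$ gives \eqref{approach}.\qed

\section{Boundary curves and geodesic subspaces}\label{sec:boundary}

\subsection{Geodesic subspaces}
For $o\in X$ write $\Lie(G)=\fk\oplus\fp$ for the Cartan decomposition at $o$, and $\fp_\C=\fp^+\oplus\fp^-$. Let $J_o\in\fk$ generate the rotation about $o$, so that $\ad J_o$ is $\pm i$ on $\fp^\pm$ and $0$ on $\fk$. The symmetry at $o$ lies in $\exp(\R J_o)$. If $B$ is the Killing form, then $B(\xi,\bar\xi)$ is positive definite on $\fp_\C$ and negative definite on $\fk_\C$. If $J_o$ normalizes the Lie algebra of a connected subgroup, then the orbit of $o$ under that subgroup is a geodesic subspace.

Let $Y\ni o$ be a geodesic subspace. Its transvections generate a connected semisimple group $M_Y\subset G$ without compact factors. The element $J_o$ normalizes $\fm_Y$, so there is a unique $\zeta\in\fm_Y$ such that $J_o-\zeta$ centralizes $\fm_Y$. We call $\zeta$ the \emph{rotation of $Y$ at $o$}. The orbit $Y^\perp=Z_G(M_Y)^\circ o$ is a geodesic subspace, and so is $M_YY^\perp$, which we identify with $Y\times Y^\perp$.

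\begin{lem}\label{parallel}
\begin{enumerate}
\item Let $\fm$ be a subalgebra of $\Lie(G)$. If the set $P=\{p\in X:[J_p,\fm]\subset\fm\}$ is nonempty, then it is a geodesic subspace and $M_P$ normalizes $\fm$.
\item The eigenvalues of $\ad\zeta$ on $\fp^+$ lie in $i\R_{\ge0}$. The fixed set of $\exp(\R\zeta)$ in $X$ is $Y^\perp$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $o\in P$, and let $N$ be the identity component of the normalizer of $\fm$. As $J_o\in\Lie(N)$, the orbit $No\subset P$ is a geodesic subspace. Suppose $\exp(\xi)o\in P$ with $\xi\in\fp$. The product of the symmetries at this point and at $o$ is $\exp(2\xi)$, and it normalizes $\fm$. Since $\ad\xi$ is diagonalizable over $\R$, we get $\xi\in\Lie(N)$. So $P=No$ and $M_P\subset N$.

(2) For $\eta,\xi\in\fp^+$ we have $[\eta,\xi]=0$, and hence
\[
B\bigl([[\eta,\bar\eta],\xi],\bar\xi\bigr)=-B\bigl([\bar\eta,\xi],\overline{[\bar\eta,\xi]}\bigr)\ge0 .
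\]
Let $\eta$ run over an orthonormal basis of the $\fp^+$-part of a simple factor of $\fm_Y$. The sum of the $[\eta,\bar\eta]$ is central in the isotropy algebra of that factor. Consequently $\zeta=i\sum c_j[\eta_j,\bar\eta_j]$, with $c_j>0$ and $(\eta_j)$ a basis of $\fp^+\cap(\fm_Y)_\C$. This gives the sign of the eigenvalues. It also shows that a vector of $\fp^+$ killed by $\zeta$ commutes with all $\eta_j$ and $\bar\eta_j$, and so with $\fm_Y$.
\end{proof}

The next lemma will supply parallel copies of $Y$ inside an obstruction.

\begin{lem}\label{structure}
Let $H\supset M_Y$ be the identity component of a real algebraic subgroup of $G$ whose radical is unipotent. If $Z_H(M_Y)^\circ$ fixes $o\in Y$, then $H$ is semisimple, $Ho$ is a geodesic subspace, and $M_{Ho}\subset H$.
\end{lem}
\begin{proof}
Let $\mathfrak a$ be the center of the radical of $\fh$. Suppose $\xi\in\mathfrak a_\C$ and $[\zeta,\xi]=i\lambda\xi$ with $\lambda>0$. By Lemma~\ref{parallel}(2), $\xi$ has no $\fp^-$-component. Its $\fp^+$-component $\xi_+$ vanishes too, because
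\[
0=B(J_o,[\xi,\bar\xi])=iB(\xi_+,\bar\xi_+).
\]
The real and imaginary parts of $\xi$ are then nilpotent elements of $\fk$, so $\xi=0$. Thus $\zeta$ centralizes $\mathfrak a$. Since $\zeta$ lies in no proper ideal of $\fm_Y$, all of $\fm_Y$ centralizes $\mathfrak a$. By hypothesis the unipotent group $\exp\mathfrak a$ fixes $o$. So $\mathfrak a=0$, and $H$ is semisimple.

Let $M_2$ be the normal subgroup of $H$ generated by $M_Y$. The other factors of $H$ centralize $M_Y$, so $Ho=M_2o$. By \cite{Mos}, the Cartan involution of $\fm_Y$ at $o$ extends to $\fh$ and then to $\Lie(G)$. Let $o'$ be the corresponding point of $X$. The product of the symmetries at $o$ and $o'$ centralizes $\fm_Y$, so $o'\in Y^\perp$.

The orbit $M_2o'$ is totally geodesic. The largest complex subspace of its tangent space at $o'$ is invariant under the isotropy group, so it is the tangent space of a product of irreducible factors. It contains the tangent space of $M_Yo'=Y\times\{o'\}$, and hence it is everything. So $M_2o'$ is a geodesic subspace, with group $M_2$. Let $\zeta_2$ be its rotation at $o'$. The rotation of $M_Yo'$ at $o'$ is $\zeta$, so $\zeta_2-\zeta\in\fh$ centralizes $\fm_Y$ and fixes $o$. Hence $\zeta_2$ fixes $o$. By Lemma~\ref{parallel}(2), $M_2o$ is a translate of $M_2o'$ by an element that centralizes $M_2$.
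\end{proof}

\subsection{Boundary arcs}
Let $X_0$ be a geodesic subspace, $G_0=M_{X_0}$ and $\fg=\Lie(G_0)$. The boundary $\partial X_0$ is a finite union of semialgebraic $G_0$-orbits. It lies in the zero set of a real polynomial that is positive on $X_0$. Fix an orbit $\mathcal O\subset\partial X_0$. We recall the realization of $X_0$ as a Siegel domain of the third kind; see \cite[Chapter III]{Sat} or \cite[\S\S9--10]{Loos}.

There are a homomorphism $\rho:\SL(2,\R)\to G_0$ with $\fg=\fg_{-2}\oplus\dots\oplus\fg_2$, a Zariski open chart $(\fg_2)_\C\times\C^{l}\times\C^{l'}$ of $\check X_0$ containing $X_0$, with coordinates $(z,v,t)$, and a bounded symmetric domain $\mathcal F\subset\C^{l'}$ about $0$, such that:
\begin{enumerate}
\item[(S1)] $\rho(\operatorname{diag}(\lambda,\lambda^{-1}))$ sends $(z,v,t)$ to $(\lambda^2z,\lambda v,t)$, and $\exp(\fg_2)_\C$ acts by translations in $z$.
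\item[(S2)] On $X_0$, $\im z$ lies in an open convex cone $\Omega\subset\fg_2$ containing $\se$. The stabilizer of $b_0=(0,0,0)$ in $Z_{G_0}(\sh)$ has a subgroup acting transitively on $\Omega$.
\item[(S3)] $\mathcal O=G_0b_0$. There is an equivariant map $q:\mathcal O\to G_0/Q$ whose fibre over $Q$ consists of the points $b_t=(0,0,t)$, $t\in\mathcal F$. These are fixed by $N^-$. For each $t\in\mathcal F$, the map $\xi\mapsto\xi\cdot b_t$ is an $\R$-linear isomorphism from $\fg_1$ onto the $v$-space.
\item[(S4)] $(\tau,t)\mapsto(\tau\se,0,t)$ is a holomorphic totally geodesic embedding $\HH\times\mathcal F\to X_0$, and $\rho$ acts on the first factor by M\"obius transformations.
\end{enumerate}
Put $o_t=(i\se,0,t)=u(i)b_t$. Conjugating $\rho$, we can make $o_0$ any given point of $X_0$. By comparing weights, for $\xi=\sum\xi_j\in\fg$ the tangent vector $\xi\cdot b_t$ has $z$-component $\xi_2$ and $v$-component $\xi_1\cdot b_t$.

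A \emph{boundary arc} is a holomorphic map $f$ from a disc about $0$ to $\check X_0$ that sends the upper half-disc into $X_0$ and the real diameter into one orbit $\mathcal O$.

\begin{lem}\label{arc}
Let $f$ be a boundary arc. Near $0$ there is an analytic curve $\varphi$ in $G_0$ that satisfies \eqref{horizontal} and $\varphi(s)b_0=f(s)$. Moreover, if $f_1$ is a holomorphic germ with $f_1(s)=\varphi(s)b_{t(s)}$ and $t(s)\in\mathcal F$ for real $s$, then
\begin{equation}\label{limit}
a(y)^{-1}\varphi(s)^{-1}f_1(s+iy)\to o_{t(0)}\qquad\text{as }s\to0,\ y\to0^+ .
\end{equation}
\end{lem}
\begin{proof}
Choose any analytic $\varphi$ with $\varphi(s)b_0=f(s)$, and let $z_s(\tau)$ be the first coordinate of $\varphi(s)^{-1}f(s+\tau)$. Then $z_s(0)=0$, and $z_s'(0)$ is the $\fg_2$-component $\xi(s)$ of $\varphi^{-1}\varphi'$. Let $\ell\ne0$ be a real linear form that is nonnegative on $\Omega$. The function $\ell\circ z_s$ vanishes at $0$ and maps a small upper half-disc into the upper half-plane. Its derivative $\ell(\xi(s))$ is therefore positive. Hence $\xi(s)\in\Omega$. By (S2) we can multiply $\varphi$ on the right by an analytic curve so that $\xi(s)=\se$.

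The coordinates of $\varphi(s)^{-1}f_1(s+\tau)$ are now $(\tau\se+O(\tau^2),\,O(\tau),\,t(s)+O(\tau))$, and (S1) gives \eqref{limit}.
\end{proof}

\subsection{Proof of Theorem~\ref{cluster}}
We argue by induction on $d$, for all $X_0$ at once. If $d=0$, take $Y=Z=\{b\}$. Let $d\ge1$.

\medskip\noindent\textbf{Step 1: a boundary face.}
The semialgebraic set $\check Z\cap\partial X_0$ has real dimension at most $2d-1$. The projective variety $\check Z$ is not contained in the bounded set $\overline{X_0}$, so $\partial Z$ separates the connected smooth locus of $\check Z$. It therefore has dimension $2d-1$. By stratification, some open subset of the smooth locus meets $\partial X_0$ exactly in a connected analytic semialgebraic hypersurface $\Sigma$, one side of which lies in $Z$. We may assume that $\Sigma$ lies in one orbit $\mathcal O$ and that $q|_\Sigma$ has constant rank. A fibre of $q|_\Sigma$ is locally the intersection of $\check Z$ with a fibre of $q$. So the fibres are complex manifolds, of some dimension $d'<d$.

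The set $\mathcal E\cap\Sigma$ is null in $\Sigma$. Choose an analytic arc $f$ in $\Sigma$, transverse to the complex tangent hyperplanes, with $f(0)\notin\mathcal E$. We also require its coordinate functions in an analytic semialgebraic chart of $\Sigma$ to be algebraically independent. Then every real algebraic set that contains the arc contains $\Sigma$. With a suitable orientation, the holomorphic extension of $f$ is a boundary arc.

Apply Lemma~\ref{arc} and Theorem~\ref{equi}, with $L=G$. Translating $Z$ by $g^{-1}$, we may assume $g=1$. Then $\varphi(0)\in N^-$ and $f(0)=b_0$. Let $\Sigma_0$ be a small connected neighbourhood of $b_0$ in its fibre of $q|_\Sigma$.

\medskip\noindent\textbf{Step 2: directions transverse to the fibre.}
By the constant rank theorem, the space
\[
\mathcal T=dq(T_{b_t}\Sigma)\subset\fg/\Lie(Q)=\fg_1\oplus\fg_2
\]
does not depend on $b_t\in\Sigma_0$, and has dimension $2(d-d')-1$. Put $\fr=\mathcal T\cap\fg_1$.

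The complex linear map $dz$ takes values in the real space $\fg_2$ on $T_{b_t}\Sigma$, so it vanishes on the complex tangent hyperplane. It does not vanish on all of $T_{b_t}\Sigma$, because $\mathcal T$ meets $\se+\fg_1$. Hence
\begin{equation}\label{dimr}
\dim_\R\fr=2(d-d')-2,
\end{equation}
and $\fr\cdot b_t$ is the image of the complex tangent hyperplane under $dv$. In particular, $\fr\cdot b_t$ is a complex subspace.

The orbit of the base point of $(G_0)_\C/Q_\C$ under $M_\C$ is smooth and open in its Zariski closure, and it contains the arc $q\circ f$. By the choice of $f$, it contains the image of a neighbourhood of $b_0$ in $\Sigma$. Since $\fm$ is graded, $\fr\subset\fm$. Let $\fm'$ be the Lie algebra generated by $\fs$ and $\fr$, and let $M'\subset M$ be its connected group.

We claim that $J_{o_t}$ normalizes $\fm'$ whenever $b_t\in\Sigma_0$. Write $J_{o_t}=\zeta+\zeta'$, where $\zeta\in\fs$ is the rotation of the disc $\HH\times\{t\}$ at $o_t$. The element $\zeta'$ centralizes $\fs$, and acts on $T_{o_t}\check X_0$ as $i-\zeta$. A Cayley transform in $\rho(\SL(2,\C))$ sends $o_t$ to $b_t$, conjugates $\zeta$ to $i\sh/2$, and fixes $\zeta'$. So $\zeta'$ fixes $b_t$ and acts on the $v$-space there by the scalar $i/2$. It preserves $\fr\cdot b_t$, and by (S3) it preserves $\fr$. This proves the claim.

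By Lemma~\ref{parallel}(1) and (S4), the set
\[
X_1=\{o_t:t\in\mathcal F,\ [J_{o_t},\fm']\subset\fm'\}
\]
is a geodesic subspace, and $M_{X_1}$ normalizes $\fm'$. Let $\check Z_1\subset\check X_1$ be the Zariski closure of $u(i)\Sigma_0$, and put $Z_1=\check Z_1\cap X_1$. The variety $\check Z_1$ is irreducible of dimension $d'$, it satisfies $u(-i)\check Z_1\subset\check Z$, and it contains $o_0\notin u(i)\mathcal E$.

\medskip\noindent\textbf{Step 3: accumulation.}
We show that for $x\in G$, $m\in M'$ and $o_t\in Z_1$, there are $z_k\in Z$ with
\begin{equation}\label{accumulate}
z_k\to b_t,\qquad\pi(xz_k)\to\pi(xmo_t).
\end{equation}
By \eqref{approach} there are $h_k=\varphi(s_k)a(y_k)$, with $s_k,y_k\to0$, such that $\Gamma xh_k\to\Gamma xm$. The varieties $h_k^{-1}\check Z$ have a fixed degree. By compactness of the Chow variety, a subsequence converges in the Hausdorff topology to an algebraic set $Z_\infty$.

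Through each $b_{t'}\in\Sigma_0$ passes an analytic arc $f_1$ in $\Sigma$ with $q\circ f_1=q\circ f$. By \eqref{limit}, $o_{t'}\in Z_\infty$. Hence $Z_\infty$ contains all of $\check Z_1$. So there are $z_k\in\check Z$ with $h_k^{-1}z_k\to o_t$. They lie in $Z$ for large $k$, and $\pi(xz_k)\to\pi(xmo_t)$. By (S1) and (S3), $z_k\to\varphi(0)b_t=b_t$.

\medskip\noindent\textbf{Step 4: induction.}
Apply the theorem to $\check Z_1\subset\check X_1$ and $u(i)\mathcal E\cap\check Z_1$. We obtain $Y_1\subset X_1$ and a point $b'$. Put
\[
Y=M'Y_1,\qquad b=u(-i)b'\in\check Z\setminus\mathcal E .
\]
For $p\in Y_1$, the set $Y$ is the orbit of $p$ under the group $M'M_{Y_1}$, whose Lie algebra is normalized by $J_p$. So $Y$ is a geodesic subspace. Since $\check Y$ is stable under $u(\C)$, it contains $b$.

The space $T_pY$ contains $\fs\cdot p$, $T_pY_1$ and $\fr\cdot p$. The first two are independent by (S4), and are fixed by $\rho(-1)$. On the third, $\rho(-1)$ acts by $-1$. Also, a nonzero nilpotent element fixes no point of $X$. Hence \eqref{dimr} gives
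\[
\dim_\R Y\ge2+2d'+\dim_\R\fr=2d .
\]
Finally, let $x\in G$, $m\in M'$ and $p\in Y_1$. By induction there are $o_{t_j}\in Z_1$ with $o_{t_j}\to b'$ and $\pi(xmo_{t_j})\to\pi(xmp)$. Then $b_{t_j}\to b$, and a diagonal argument with \eqref{accumulate} finishes the proof.\qed

\section{Conservation of intersections}\label{sec:cons}

Fix $k\ge1$ and holomorphic sections $f_0,\dots,f_k$ of one positive power of the canonical bundle of $S$, bounded for the invariant metric. Put $F=(f_1,\dots,f_k)/f_0$, defined where $f_0\ne0$. We call a $k$-dimensional geodesic subspace \emph{idle} if the restriction of $F\circ\pi$ to it has no nondegenerate zero. Nondegenerate zeros persist under perturbation. So for any such subspace $Y$, the set $\{g\in G:gY\text{ is idle}\}$ is closed and left $\Gamma$-invariant.

\begin{prop}\label{conservation}
Let $Y\ni o$ be a geodesic subspace of dimension $k$, let $\mu$ be an $M_Y$-invariant probability measure on $\Gamma\backslash G$, and let $\beta:D\to Y^\perp$ be a holomorphic map from a connected Riemann surface. Suppose that $x(Y\times\{\beta(\lambda)\})$ is idle for all $x\in\supp\mu$ and all $\lambda$ in some real-analytic arc of $D$. Then the same holds for all $\lambda\in D$.
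\end{prop}

We will show that the mean number of zeros per unit volume of $Y$ is essentially independent of $\lambda$. As $\lambda$ moves, zeros could degenerate or escape to infinity. We cut off those that are within $e^{-T}$ of degenerating, and control the cutoff by an estimate of Chern--Levine--Nirenberg type.

\begin{proof}
By connectedness we may assume that $D$ is a disc, relatively compact in the domain of $\beta$, and that the arc is a line segment. For $x\in\Gamma\backslash G$ we pull back $f_i$ and $F$ to $Y\times D$ by
\[
\Phi_x(z,\lambda)=\pi\bigl(x\cdot(z,\beta(\lambda))\bigr),
\]
and we omit $x$ from the notation. These objects are \emph{equivariant}, since $\Phi_{xm}(z,\lambda)=\Phi_x(mz,\lambda)$ for $m\in M_Y$.

Normalize the K\"ahler form $\omega$ of $S$ so that $dd^c\log\norm{f_0}^2=-\omega$ where $f_0\ne0$. Then $\alpha=\Phi_x^*\omega=\omega_Y+\beta^*\omega$ does not depend on $x$. Put $\omega_0=\omega_Y+dA$, where $dA$ is the area form of $D$. Fix a smooth $\phi\ge0$ with compact support in $D$. Below, $T$ is large, and positive constants $c,C$ do not depend on $x$ or $T$.

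\medskip\noindent\textbf{Step 1: branches of zeros.}
Using $M_Y$ we can move any point of $Y$ to $o$. In a fixed chart about $o$, and a fixed trivialization of the homogeneous line bundle, the $f_i$ are holomorphic functions bounded independently of $x$. Their derivatives are bounded too. The section $f_0^{k+1}d_zF_1\wedge\dots\wedge d_zF_k$ is a polynomial in the $f_i$ and their derivatives, so it is holomorphic and bounded. Define the equivariant function
\[
\psi=\log\norm{f_0^{k+2}\,d_zF_1\wedge\dots\wedge d_zF_k}-C\le0 .
\]
The nondegenerate zeros of $F(\cdot,\lambda)$ are the zeros where $\psi>-\infty$. Where $\psi$ is finite, $-dd^c\psi$ is a multiple of the curvature form of the bundle, so
\begin{equation}\label{curvature}
-C\omega_0\le dd^c\psi\le C\omega_0 .
\end{equation}

Suppose that $F=0$ and $\psi\ge-T$ at $(z_0,\lambda_0)$. Then $|f_0|$ and $|\det\partial_zF|$ are at least $ce^{-T}$ there. By the implicit function theorem with Cauchy's estimates, there is a constant $B_1$ such that the following holds with $r=e^{-B_1T}$. The equation $F(z,\lambda)=\varepsilon$ has a holomorphic solution $z(\varepsilon,\lambda)$ for $|\varepsilon|,|\lambda-\lambda_0|<r$, with $z(0,\lambda_0)=z_0$. This branch stays within distance $1$ of $z_0$, and $\psi\ge-T-1$ along it. No other zero of $F(\cdot,\lambda_0)$ lies within distance $r$ of $z_0$. By uniqueness of continuation, distinct such zeros over $\lambda_0$ have disjoint branches. Put $\delta=r^3$. Cauchy's estimate for $\partial_\varepsilon\partial_\lambda z$ gives
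\begin{equation}\label{slope}
1+|\partial_\lambda z(0,\lambda_0)|^2\le C\bigl(1+|\partial_\lambda z(\varepsilon,\lambda_0)|^2\bigr)\qquad(|\varepsilon|\le\delta).
\end{equation}

\medskip\noindent\textbf{Step 2: averaging.}
Write $\EE$ for integration in $x$ against $\mu$. The average of an equivariant form is $M_Y$-invariant. Since $M_Y$ contains the symmetries of $Y$, invariant forms of odd degree on $Y$ vanish, and all invariant forms on $Y$ are closed.

Fix a smooth $\chi\ge0$ supported in the unit ball of $Y$ about $o$, with $\chi(o)>0$. For an equivariant function $h$ on the set of nondegenerate zeros, put
\[
\av h(\lambda)=\EE\sum_z\chi(z)h(z,\lambda),
\]
where $z$ runs over the nondegenerate zeros of $F(\cdot,\lambda)$. These zeros form holomorphic sheets $z(\lambda)$, and we differentiate $h$ along the sheets. Suppose that $h$ is a smooth function of $\psi$ vanishing near $-\infty$, or a derivative of one. By Step 1 the sum has boundedly many terms, with bounded derivatives. For a real partial derivative $\partial$ on $D$ we get
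\[
\partial\av h=\av{\partial h}+\EE\sum_z h\,d\chi(\partial z).
\]
With $d\chi$ replaced by an arbitrary compactly supported $1$-form, the last term defines an $M_Y$-invariant current on $Y$. This is an invariant form of degree $2k-1$, so it is zero. Thus
\begin{equation}\label{commute}
\partial\av h=\av{\partial h}.
\end{equation}

\medskip\noindent\textbf{Step 3: two bounds.}
We claim that
\begin{equation}\label{bounds}
\av1\le C,\qquad\int_D\phi\,\bigl\langle(1+|z'|^2)\mathbf 1_{\psi\ge-T}\bigr\rangle\,dA\le CT .
\end{equation}
Let
\[
U=\sigma\Bigl(\log\bigl(\delta^2\norm{f_0}^2+\textstyle\sum_{i\ge1}\norm{f_i}^2\bigr)\Bigr),\qquad\theta=\alpha+dd^cU,
\]
where $\sigma$ is smooth and convex, equals the identity on $[-B_2T,\infty)$, and is constant on $(-\infty,-B_2T-1]$. Then $\theta$ is a closed semipositive form and $|U|\le CT$. For fixed $T$, the derivatives of $U$ are bounded uniformly in $x$, so $d$ commutes with $\EE$. If the constant $B_2$ is large, then near $\{\psi\ge-T-1\}$ we have
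\[
\theta=F^*\nu,\qquad\nu=dd^c\log(\delta^2+|\varepsilon|^2).
\]
The measure $\nu^k$ gives the ball $|\varepsilon|\le\delta$ a positive mass independent of $\delta$.

On a fibre $Y\times\{\lambda\}$, the form $\EE(\theta^j\wedge\omega_Y^{k-j})-\omega_Y^k$ is the differential of an invariant form. So on every fibre
\begin{equation}\label{bezout}
\EE(\theta^j\wedge\omega_Y^{k-j})=\omega_Y^k\qquad(0\le j\le k).
\end{equation}
Let $Y(2)$ be the ball of radius $2$ about $o$. By Step 1, each zero in $\supp\chi$ with $\psi\ge-T$ contributes at least $c$ to the integral of $\theta^k$ over $Y(2)\times\{\lambda\}$. Taking $j=k$ and letting $T\to\infty$, we get the first bound.

Along the branches, $\theta^k\wedge\omega_0=(1+|\partial_\lambda z|^2)\,F^*\nu^k\wedge dA$. By \eqref{slope}, the integral in \eqref{bounds} is therefore at most
\begin{equation}\label{mass}
C\int_{Y(2)\times D}\phi\,\EE(\theta^k\wedge\omega_0).
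\end{equation}
Put $\Xi=\omega_0\wedge\sum_{j<k}\theta^j\wedge\alpha^{k-1-j}$. This is a closed positive $(k,k)$-form, and
\[
\theta^k\wedge\omega_0=\alpha^k\wedge\omega_0+dd^c(U\Xi).
\]
By invariance, $\EE(U\Xi)=A_0(\lambda)\,\omega_Y^k+\gamma_\lambda\wedge dA$, where $A_0$ is a function and each $\gamma_\lambda$ is an invariant form on $Y$. Hence $dd^c\EE(U\Xi)=dd^cA_0\wedge\omega_Y^k$. From $|U|\le CT$ and \eqref{bezout} we get $|A_0|\le CT$. Moving $dd^c$ from $A_0$ to $\phi$ shows that \eqref{mass} is at most $CT$. This proves the claim.

\medskip\noindent\textbf{Step 4: the number of zeros is constant.}
Choose a smooth convex function $\vartheta$ that vanishes on $(-\infty,-3]$ and has $\vartheta''\ge1$ on $[-2,-1]$. Along the sheets, \eqref{curvature} gives $|\Delta\psi|\le C(1+|z'|^2)$. Therefore
\[
T^{-2}|\nabla\psi|^2\,\mathbf 1_{-2T\le\psi\le-T}\le\Delta\bigl(\vartheta(\psi/T)\bigr)+CT^{-1}(1+|z'|^2)\mathbf 1_{\psi\ge-3T}.
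\]
Apply $\av\cdot$ and integrate against $\phi$. By \eqref{commute}, used twice, the first term on the right gives $\int\Delta\phi\,\av{\vartheta(\psi/T)}\,dA$. By \eqref{bounds},
\begin{equation}\label{energy}
\int_D\phi\,\bigl\langle T^{-2}|\nabla\psi|^2\,\mathbf 1_{-2T\le\psi\le-T}\bigr\rangle\,dA\le C .
\end{equation}

Let $\eta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. The functions $N_T=\av{\eta(\psi/T)}$ increase to the bounded function $N=\av1$. By \eqref{commute}, \eqref{energy} and the Cauchy--Schwarz inequality,
\[
\int_D\phi\,|\nabla N_T|\,dA\le C\Bigl(\int_D\phi\,\av{\mathbf 1_{\psi\le-T}}\,dA\Bigr)^{1/2}.
\]
The right side tends to $0$ by dominated convergence. Since $\phi$ is arbitrary, $N$ is constant almost everywhere. Each $N_T$ vanishes on the given segment. Integrating $\nabla N_T$ along perpendicular segments shows that $N_T\to0$ in $L^1$ on a small adjacent rectangle. So $N=0$ almost everywhere.

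Suppose there were a nondegenerate zero $(z,\lambda)$ for some $x\in\supp\mu$. Moving $x$ by $M_Y$, we may take $z=o$. The zero persists for nearby $x$ and $\lambda$, so $N>0$ on an open set. This is a contradiction.
\end{proof}

\section{Existential closedness}\label{sec:ec}

\subsection{Isolated intersections}
Until Section~\ref{last} we assume that $\mathbf G$ is $\Q$-simple. Then every proper weakly special subvariety of positive dimension lies in a proper special subvariety. Let $\bar S$ be the Baily--Borel compactification \cite{BB}.

The Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite[Theorem 1.1]{MPT} says the following. If $V\subset\check X\times S$ is algebraic, then any component of $V\cap E_\pi$ of dimension greater than $\dim V-n$ projects into a proper weakly special subvariety of $S$. So if $\dim V=n$, every point $(z,w)\in V\cap E_\pi$ with $w$ generic is isolated. We need a uniform version.

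\begin{lem}\label{uniform}
Let $\mathcal C$ be the Chow variety of $n$-dimensional cycles of a given degree in $\check X\times\bar S$. There is a closed algebraic set $S'\subset S$, containing no generic point, such that for every $C\in\mathcal C$ each point $(z,w)\in|C|\cap E_\pi$ with $w\notin S'$ is isolated.
\end{lem}
\begin{proof}
The set of $(C,z)\in\mathcal C\times X$ with $(z,\pi(z))\in|C|$ is closed analytic. So is the subset where its fibres over $\mathcal C$ have positive local dimension. Since $\mathcal C$ is compact, the image of this subset in $X$ is closed analytic. It is $\Gamma$-invariant, so it descends to a closed analytic set $S'\subset S$.

The map $\pi$ is definable in $\R_{\mathrm{an},\exp}$ on an open semialgebraic fundamental set \cite{KUY}. Hence $S'$ is definable, and it is algebraic by the definable Chow theorem \cite{PS}. By Ax--Schanuel it contains no generic point.
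\end{proof}

\begin{lem}\label{persist}
Let $C_j\to C$ in $\mathcal C$, and let $P$ be an isolated point of $|C|\cap E_\pi$. Then there are $P_j\in|C_j|\cap E_\pi$, for large $j$, with $P_j\to P$.
\end{lem}
\begin{proof}
Near $P$ the graph is the zero set of a holomorphic map $\Psi$ to $\C^n$. Let $O$ be any small ball about $P$. There is $\epsilon>0$ such that $|\Psi|>\epsilon$ on $|C_j|\cap\partial O$ for large $j$. The set $|C_j|\cap O\cap\{|\Psi|<\epsilon\}$ is then nonempty for large $j$, has pure dimension $n$, and maps properly to the $\epsilon$-ball of $\C^n$. The fibres are compact analytic subsets of $O$, hence finite. So the map is onto, and $0$ is a value.
\end{proof}

\subsection{Proof of Theorem~\ref{geodesic}}
Let $W'\subsetneq W$ be Zariski closed, and suppose that $\pi(Y)$ misses $W\setminus W'$. Choose a smooth generic point $w\in W\setminus W'$. There is a Zariski open set $O\ni w$ in $S\setminus W'$ on which $W$ is cut out by regular functions $F_1,\dots,F_k$ with independent differentials. Take a section $f_0$ of a power of the Baily--Borel line bundle that vanishes on $\bar S\setminus O$ but not at $w$. After replacing $f_0$ by a high power, the $f_i=F_if_0$ extend to sections that vanish on $\bar S\setminus O$. These are cusp forms, and they are bounded because the invariant metric has logarithmic growth at the boundary \cite{Mum}.

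We are thus in the setting of Section~\ref{sec:cons}. The zero set of $F$ is the smooth variety $W^0=W\cap\{f_0\ne0\}$, and $Y$ is idle.

\medskip\noindent\textbf{Claim.} \emph{Some translate $gY$, $g\in G$, is not idle.}

Choose $g_0$ such that $g_0Y$ contains a lift of $w$. By Ax--Schanuel, applied to $g_0\check Y\times W$, this intersection is isolated. By Lemma~\ref{persist}, $gY$ meets $\pi^{-1}(W^0)$ for all $g$ near $g_0$. The action map $G\times Y\to X$ is a submersion, so by Sard's theorem the intersection is transverse for almost all $g$. This proves the claim.

\medskip
Call a geodesic subspace $Y_1$ \emph{blocked} if it contains a translate $Y_0$ of $Y$ such that $mY_0$ is idle for every $m\in M_{Y_1}$. The subspace $Y$ is blocked. By the claim $X$ is not, since the compact factors of $G$ act trivially. Choose a generic blocked $Y_1$ of maximal dimension, with $Y_0$ as in the definition. Fix $o\in Y_0$ and put $M_1=M_{Y_1}$.

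By \cite{Rat2} and \cite[Proposition 3.2]{Sh91}, we have $\overline{\Gamma M_1}=\Gamma H$. Here $H$ is the identity component of the real points of the smallest $\Q$-subgroup containing $M_1$, its radical is unipotent, and $\Gamma\cap H$ is a lattice in $H$. Since idleness is a closed condition, $hY_0$ is idle for all $h\in H$.

\medskip\noindent\textbf{Case 1: $Z_H(M_1)^\circ$ fixes $o$.}
By Lemma~\ref{structure}, $H$ is semisimple and $Y_2=Ho$ is a geodesic subspace with $M_{Y_2}\subset H$. So $Y_2$ is blocked. The arithmetic quotient $(\Gamma\cap H)\backslash Y_2$ maps properly and holomorphically to $S$, so $\pi(Y_2)$ is algebraic by \cite{BB,Bor}. A totally geodesic algebraic subvariety is weakly special \cite[Theorem 4.3]{Moo}. As $Y_2\supset Y_1$ is generic and has positive dimension, $Y_2=X$. This contradicts the claim.

\medskip\noindent\textbf{Case 2: $Z_H(M_1)^\circ$ moves $o$.}
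The orbit $Z_H(M_1)^\circ o\subset Y_1^\perp$ is a semialgebraic manifold of positive dimension. Choose in it a nonconstant analytic semialgebraic arc through $o$. Its Zariski closure in the compact dual of $Y_1^\perp$ is a complex curve. Let $\beta$ be the normalization map of this curve, defined on a compact Riemann surface $\check D$. Let $D$ be the component of $\beta^{-1}(Y_1^\perp)$ that contains a lift of the arc.

For $\lambda$ on the arc we have $Y_0\times\{\beta(\lambda)\}=hY_0$ with $h\in Z_H(M_1)^\circ$. So Proposition~\ref{conservation} applies to $Y_0$ and the Haar measure of $\Gamma\backslash\Gamma H$. Writing $G_0=M_{Y_1^\perp}$, we conclude that
\begin{equation}\label{idle}
mg'Y_0\text{ is idle whenever }m\in M_1,\ g'\in G_0\text{ and }g'o\in\beta(D).
\end{equation}

The map $\beta$ is bounded and nonconstant on $D$, so the semialgebraic set $\partial D$ is infinite. It contains an analytic arc that maps into a single $G_0$-orbit and has $D$ on one side. For each special $\check T$, only finitely many $\lambda\in\check D$ satisfy $\check Y_1\times\{\beta(\lambda)\}\subset\check T$, because the condition is algebraic and fails when $\beta(\lambda)=o$. We can therefore find a boundary arc $f$ of $Y_1^\perp$ that sends the upper half-disc into $\beta(D)$ and for which $\check Y_1\times\{f(0)\}$ is generic.

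Take Siegel coordinates on $Y_1^\perp$ with $o_0=o$, and apply Lemma~\ref{arc} and Theorem~\ref{equi}. We obtain $g\in G_0$ with $gb_0=f(0)$. Let $m\in M_1$ and $m'\in\rho(\SL(2,\R))$. By \eqref{approach} and \eqref{limit}, $\Gamma mgm'$ is a limit of points $\Gamma mg'_j$, where $g'_j\in G_0$ and $g'_jo=f(s_j+iy_j)\in\beta(D)$. By \eqref{idle}, $mgm'Y_0$ is idle.

Now consider the geodesic subspace
\[
Y_2=Y_1\times g\rho(\SL(2,\R))o,\qquad M_{Y_2}=M_1\cdot g\rho(\SL(2,\R))g^{-1}.
\]
It contains $gY_0$, and we have just shown that it is blocked. It is generic, because $\check Y_2\supset\check Y_1\times\{f(0)\}$. Since $\dim Y_2=\dim Y_1+1$, this contradicts the choice of $Y_1$.\qed

\subsection{Proof of Theorem~\ref{main}}
Let $V'\subsetneq V$ be Zariski closed. We must find a point of $E_\pi$ in $V\setminus V'$. By Baire's theorem there is a smooth point $(z,w)\in V\setminus V'$, with $z\in X$ and with $z$ and $w$ generic, at which the first projection has nonzero differential. Cutting by general hyperplanes through this point and taking a component, we may assume that $\dim V=n$. Let $S'$ be given by Lemma~\ref{uniform} for the degree of the closure $\bar V\subset\check X\times\bar S$.

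Let $\check Z$ be the closure of the first projection of $V$, and let $d\ge1$ be its dimension. Choose a smooth dense Zariski open set $V^0\subset V\setminus V'$ that maps submersively to the smooth locus of $\check Z$. For each proper special subvariety of $S$, its preimage in $V^0$ has dimension less than $n$. It therefore meets a general fibre $V^0_b\subset S$ in dimension less than $n-d$. Hence there is a countable union $\mathcal E$ of proper closed subvarieties of $\check Z$ such that every $b\in\check Z\setminus\mathcal E$ is generic and has a generic point in its fibre $V^0_b$.

Apply Theorem~\ref{cluster} with $X_0=X$ and this $\mathcal E$, and obtain $b$ and $Y$. The subspace $Y$ is generic because $b\in\check Y$. Since $\dim Y\ge d$, the closure of $V^0_b$ contains an irreducible subvariety $W$ of dimension $n-\dim Y$ that passes through a generic point of $V^0_b$. By Theorem~\ref{geodesic} there is $p\in Y$ with
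\[
w_0=\pi(p)\in V^0_b\setminus S'.
\]
By Theorem~\ref{cluster} there are $z_j\in\check Z\cap X$ and $\gamma_j\in\Gamma$ with $z_j\to b$ and $\gamma_jz_j\to p$. Since $V^0\to\check Z$ is a submersion at $(b,w_0)$, there are $w_j\to w_0$ with $(z_j,w_j)\in V$.

Let $\Gamma$ act on the first factor of $\check X\times\bar S$. This preserves degrees, so along a subsequence $\gamma_j\bar V$ converges to a cycle $C\in\mathcal C$. Its support contains $(p,w_0)\in E_\pi$, and this point of $|C|\cap E_\pi$ is isolated because $w_0\notin S'$. Lemma~\ref{persist} gives $p_j\to p$ with $(p_j,\pi(p_j))\in\gamma_jV$. Put $z'_j=\gamma_j^{-1}p_j$. Then
\[
(z'_j,\pi(z'_j))\in V\cap E_\pi .
\]
The invariant distance from $z'_j$ to $z_j$ tends to $0$. On a bounded domain it dominates a multiple of the Euclidean distance, so $z'_j\to b$. Thus these solutions converge to $(b,w_0)\notin V'$, and all but finitely many lie outside $V'$.\qed

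\subsection{Proof of Theorem~\ref{iff}}\label{last}
If $\mathbf G$ is $\Q$-simple, the closure of a broad and free variety satisfies the hypotheses of Theorem~\ref{main}.

Otherwise write $X=X_1\times X_2\subset\C^{n_1}\times\C^{n_2}$, where $X_1$ belongs to a $\Q$-simple factor with $n_1$ as small as possible. Then $n_1\le n_2$. Let $\pi_1:X_1\to S_1$ be the associated uniformization, and write $w_1\in S_1$ for the image of $w\in S$. Choose:
\begin{itemize}
\item a generic point $(c_1,c_2)\in X$;
\item a dominant rational map $h:S_1\dashrightarrow\C^{n_1}$, regular at $\pi_1(c_1)$, with $h(\pi_1(c_1))\ne c_1$;
\item an injective linear map $A:\C^{n_1}\to\C^{n_2}$ with nonzero component in every factor of $X_2$.
\end{itemize}
For $\epsilon>0$, let $V\subset\C^n\times S$ be the closure of the graph given by
\[
z_1=h(w_1),\qquad z_2=c_2+\epsilon^{-1}A(z_1-c_1).
\]
It dominates $S$, so it is broad and its second projection is free. Its first projection is dense in an affine subspace $Z$ through $(c_1,c_2)$. By the Ax--Lindemann theorem \cite{KUY}, the Zariski closure of $\pi(Z\cap X)$ is weakly special. It contains a generic point and is nonconstant in every factor, so it equals $S$. Thus $V$ is free.

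Suppose that $(z,\pi(z))\in V$. Since $X_2$ is bounded, $z_1-c_1=O(\epsilon)$. For small $\epsilon$, the map $h$ is then regular at $\pi_1(z_1)$ and $z_1=h(\pi_1(z_1))$. This equation has no solution near $c_1$. Hence $V\cap E_\pi$ is empty for small $\epsilon$.\qed

\end{document}
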